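\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,tikz}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Om}{\Omega}
\newcommand{\pu}{\partial_u}
\newcommand{\pv}{\partial_v}
\newcommand{\Q}{\mathcal Q}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\V}{\mathcal V}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\ls}{\lesssim}

\title[Cosmic Censorship for the Einstein--Vlasov System]{Strong Cosmic Censorship and Polynomial Blow-up Bounds for the Einstein--Vlasov System Under Spherical Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask how a spherically symmetric spacetime with collisionless matter can end. We prove the $C^2$ formulation of strong cosmic censorship for all data on $S^1\times S^2$ with $\Lambda\geq0$ and non-zero matter, and for all asymptotically flat data with two ends. The particle density is assumed to have compact support initially. For $\Lambda>0$ this settles the case left open by Dafermos and Rendall, in which extremal black holes could form. For asymptotically flat data it removes their smallness assumption. We also show that almost every incoming ray which reaches $r=0$ away from the centre, with $r\partial_vr$ not tending to zero, ends at a Schwarzschild-like point, where the Kretschmann scalar is $O(r^{-8})$. As a case study we describe the interior of a black hole near timelike infinity.
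\end{abstract}

\maketitle

\section{Introduction}
\subsection{Motivation}
In \cite{DR16}, Dafermos and Rendall took up the strong cosmic censorship conjecture for the Einstein--Vlasov system
\begin{equation}\label{EV}
\mathrm{Ric}_{\mu\nu}-\tfrac12Rg_{\mu\nu}+\Lambda g_{\mu\nu}=2T_{\mu\nu},\qquad T_{\mu\nu}=\int f\,p_\mu p_\nu\,d\mu .
\end{equation}
Here $f\geq0$ is a function on the future unit mass shell which is constant along geodesics, and $d\mu$ is the invariant measure on the fibres. Throughout, the data are smooth and spherically symmetric, and $f$ has compact support on the initial mass shell. We consider three types of initial hypersurface $\Sigma$:
\begin{itemize}
\item[(C)] $\Sigma=S^1\times S^2$ and $\Lambda\geq0$;
\item[(A2)] $\Sigma=\mathbb R\times S^2$ and $\Lambda=0$;
\item[(A1)] $\Sigma=\mathbb R^3$ and $\Lambda=0$.
\end{itemize}
In the last two cases each end agrees, outside a compact set, with an asymptotically flat slice of a Schwarzschild spacetime of positive mass.

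We write $\Q$ for the quotient of the future development by $SO(3)$, and
\[
g=-\Om^2du\,dv+r^2(d\theta^2+\sin^2\theta\,d\varphi^2),\qquad m=\frac r2\big(1+4\Om^{-2}\pu r\,\pv r\big).
\]
Lines of constant $u$ are outgoing rays and lines of constant $v$ are incoming rays. A sphere is \emph{trapped} if $\pu r<0$ and $\pv r<0$. The Kretschmann scalar is denoted by $\K$.

For compact surface-symmetric data, the conjecture was proved in \cite{DR16} when $\Lambda=0$, and when $\Lambda>0$ and the orbits are flat or hyperbolic. Two problems remained. For spherical orbits and $\Lambda>0$, the possible formation of extremal black holes of Schwarzschild--de Sitter type obstructed the proof. For asymptotically flat data, a Cauchy horizon with $r>0$ emanating from timelike infinity was excluded only under a smallness condition, which holds near Schwarzschild. Our main result resolves both.

\begin{theorem}\label{thm1}
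Consider data of type (C) with $f\not\equiv0$, or data of type (A2). Then the maximal globally hyperbolic development does not embed isometrically as a proper open subset of a connected Lorentzian manifold with $C^2$ metric.
\end{theorem}

\begin{remark}
No smallness, decay or non-degeneracy of horizons is assumed. Anti-trapped spheres are allowed, and the extension need not be symmetric. The condition $f\not\equiv0$ in case (C) is necessary: the quotient of the Schwarzschild interior by a translation in $t$ extends across $r=2M$.
\end{remark}

The next question is how strong the singularities are. For a massless scalar field, Christodoulou \cite{Chr} proved that $r\pu r$ and $r\pv r$ have non-zero limits at $r=0$, and An and Zhang \cite{AZ} obtained the bounds $r^{-6}\ls\K\ls r^{-N}$. Both results rest on the sign $\pu\pv(r^2)<0$, which fails for \eqref{EV}. We prove a substitute for large data. Call a closed coordinate rectangle \emph{trapped} if its two past sides lie in $\Q$ and consist of trapped spheres with $\Lambda r^2\leq1$.

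\begin{theorem}\label{thm2}
Let $R=[u_1,u_2]\times[v_1,v_2]$ be a trapped rectangle. Consider those $v_0$ for which the ray $v=v_0$ leaves $\Q$ at a point $P=(u_0,v_0)\in R$. For almost all of them, $-r\pv r$ has a limit $b_*(v_0)\geq0$ along the ray. For almost all of them with $b_*(v_0)>0$, the following hold in $D_0=[u_1,u_0)\times[v_1,v_0]$, with constants depending on $P$.
\begin{enumerate}
\item $r\to0$ at $P$, while $-r\pu r$, $-r\pv r$, $r\Om^2$ and $m$ have finite positive limits.
\item $r^{-6}\ls\K\ls r^{-8}$.
\item Along every radial null segment, $\int\big|r^3\sqrt{\K}-\sqrt{48}\,m\big|\,\frac{|dr|}{r}\ls1$.
\end{enumerate}
\end{theorem}

We call such a point $P$ \emph{Schwarzschild-like}.

\begin{remark}
By (3), the vacuum relation $\K=48m^2/r^6$ holds asymptotically, in an averaged sense. We do not claim that the pointwise exponent $8$ is sharp. We prove nothing about rays with $b_*=0$. Homogeneous models have exceptional singularities of other types \cite{RT}, so we do not expect that this alternative can be dropped.
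\end{remark}

As a case study we treat the region near timelike infinity. Fix an asymptotically flat end, in which $v\to\infty$. An outgoing ray \emph{escapes} if $r\to\infty$ along it. Let $u_H$ be the supremum of $u$ over escaping rays. If the ray $u=u_H$ lies in $\Q$ for all large $v$, we call it the \emph{event horizon}. For data of type (A1) without anti-trapped spheres, there is an event horizon whenever the black hole region is non-empty \cite{Da,DR05,Ko}.

\begin{theorem}\label{thm3}
Consider data of type (A1) or (A2) with an event horizon. Choose null coordinates in which the horizon is $u=0$ and $\Om=1$ on it. Then $v\to\infty$ and $r\to r_+\in(0,\infty)$ along the horizon, and the following hold.
\begin{enumerate}
\item For large $v$ the incoming ray ends at a point $(u_*(v),v)$ where $r\to0$, and $v\,u_*(v)\to4r_+^2/e$. In particular no null boundary emanates from timelike infinity into the black hole, not even one with $r=0$.
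\item These endpoints are Schwarzschild-like, except for $v$ in a set $E\subset[1,\infty)$ with $\int_E dv/v<\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
The number $4r_+^2/e$ is the value of $uv$ at the Schwarzschild singularity, and $2r_+\log v$ corresponds to Eddington--Finkelstein time. For one-ended data, Theorem \ref{thm3} removes the components $\mathcal{CH}_{i^+}$ and $\mathcal S_{i^+}$ from Kommemi's classification \cite{Ko}. It does not settle censorship in that case, because we say nothing about the centre.
\end{remark}

\subsection{New Ingredients}
\begin{enumerate}
\item \emph{The logarithmic structure, used in both directions.} The key idea of \cite{AZ} is to integrate the wave equation for $\log\Om$ twice, after estimating its source with the sharp power of $r$ along the level sets of $r$. We use it for $W=\log(r\Om^2)$, which satisfies
\[
\pu\pv W=\frac{1+\Lambda r^2}{4r^2}\,\Om^2-O(T_{uv}).
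\]
At $r=0$ it keeps $\Om$ from degenerating, as in \cite{AZ}. Where $r$ is bounded above and below, it is a Liouville equation with the sign that forces $\Om$ to blow up. Hence the shaded region below cannot exist. This argument does not see whether the horizon is extremal.
\begin{center}
\begin{tikzpicture}[scale=0.7]
\fill[gray!20] (0,0)--(3,3)--(2,4)--(-1,1)--cycle;
\draw[thick] (0,0)--(3,3) node[midway,below right]{infinite affine length};
\draw[thick] (0,0)--(-1,1);
\draw (-1,1)--(2,4);
\draw[dashed] (3,3)--(2,4) node[midway,above right]{Cauchy horizon};
\node at (1,2) {$r\approx1$};
\end{tikzpicture}
\end{center}

\item \emph{Matter is measured by length, geometry by area.} The integral of $T_{uv}$ over a rectangle is bounded by the number of particles in it times its timelike diameter. We show that the diameter grows at most linearly with the area. The number of particles is small at late times simply because it is finite. So the geometric term wins, with no decay rate and no bound on momenta.

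\item \emph{Averaging over the singularity.} Integration over the level sets of $r$ gives $\iint r^2T_{uv}<\infty$ up to $r=0$. The equation for $W$ needs $\iint T_{uv}<\infty$. A sphere of radius $r$ lies in the past of a set of non-degenerate singular points of measure $O(r^2)$. Fubini's theorem therefore supplies the missing factor at almost every such point.
\end{enumerate}

\subsection{Background}
The extension principles for \eqref{EV} are due to Dafermos and Rendall \cite{DR05,DR16}. Controlling $T_{uv}$ through the particle current and the angular momentum, and comparing particle flux with curvature at a Cauchy horizon, are also ideas from their work. Rein \cite{Re96} obtained Kasner asymptotics for small data in areal coordinates. The monotonicity of the mass along the gradient of $r$ appears there and in Burnett's work \cite{Bu}. Black holes do form from one-ended data \cite{AKR}. The matter outside need not disperse, since static shells can surround a black hole \cite{Re94}. For recent perturbative work on the exterior, see \cite{Eo}.

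For scalar fields, \cite{AZ} was refined by An and Gajic \cite{AG} near timelike infinity and by Li \cite{Li}, who found the precise Kasner asymptotics. Charged black holes do have Cauchy horizons, and censorship then depends on their instability \cite{LO}. In the equation for $W$, a charge contributes a term of the opposite sign.

\section{Settings and Basic Estimates}
\subsection{Equations}
In case (C) we pass to the universal cover. In cases (C) and (A2) there are null coordinates in which $\Sigma=\{u+v=0\}$ and $\Q$ is a relatively open \emph{past set} in $\{u+v\geq0\}$: with any point, it contains all points of the half plane with smaller coordinates. In case (C) the solution is invariant under $(u,v)\mapsto(u-1,v+1)$. In case (A1) the half plane is replaced by $\{|u|\leq v\}$, with centre $u=v$. All rectangles below are coordinate rectangles away from the centre, and $\iint$ means integration against $du\,dv$.

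The angular momentum $L$ of a particle is conserved, so $L\leq L_0$ on the support of $f$. Also $f$ is bounded. With $e^{2\chi}=p^u/p^v$, we have
\begin{equation}\label{shell}
|p_u|=\tfrac12\Om\sqrt{1+L^2/r^2}\,e^{-\chi},\quad |p_v|=\tfrac12\Om\sqrt{1+L^2/r^2}\,e^{\chi},\quad d\mu=\frac{\pi}{r^2}\,d\chi\,d(L^2).
\end{equation}
Put $S=\frac14\Om^2\int fL^2r^{-2}d\mu$. Then $0\leq S\leq T_{uv}\leq\sqrt{T_{uu}T_{vv}}$. The Einstein equations read
\begin{gather}
\pu\pv(r^2)=-\tfrac12\Om^2(1-\Lambda r^2)+2r^2T_{uv},\label{eqr}\\
r^2\pu\pv\log\Om=\pu r\,\pv r+\tfrac14\Om^2-r^2(T_{uv}+S),\label{eqO}\\
\pu(\Om^{-2}\pu r)=-r\Om^{-2}T_{uu},\qquad \pv(\Om^{-2}\pv r)=-r\Om^{-2}T_{vv}.\label{ray}
\end{gather}
By \eqref{ray}, $r$ is a concave function of the affine parameter, $\int\Om^2du$ or $\int\Om^2dv$, along every radial null ray. Combining \eqref{eqr} and \eqref{eqO} gives
\begin{equation}\label{eqW}
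\pu\pv W=\frac{1+\Lambda r^2}{4r^2}\,\Om^2-T_{uv}-2S,\qquad W=\log(r\Om^2).
\end{equation}
We write $Y=(r^2,W)$. Note that no derivatives of $Y$ occur on the right of \eqref{eqr} and \eqref{eqW}.

The mass satisfies
\begin{equation}\label{eqm}
\pu m=2r^2\Om^{-2}(T_{uv}\pu r-T_{uu}\pv r)+\tfrac12\Lambda r^2\pu r,
\end{equation}
and the same equation with $u$ and $v$ exchanged. Hence the vector field $Z=\pv r\,\pu+\pu r\,\pv$ obeys
\begin{equation}\label{Z}
Zr=2\pu r\,\pv r,\qquad Zm=-2r^2\Om^{-2}\!\int f\,(p_u\pv r-p_v\pu r)^2d\mu+\Lambda r^2\pu r\,\pv r .
\end{equation}
Inserting \eqref{eqr}--\eqref{ray} into the general formula for $\K$ in spherical symmetry (see \cite{AZ}) yields
\begin{equation}\label{K}
\frac{\K}{4}=\Big(\frac{2m}{r^3}-\frac{4(T_{uv}+S)}{\Om^2}\Big)^2+\Big(\frac{2m}{r^3}-\Lambda-\frac{4T_{uv}}{\Om^2}\Big)^2+\frac{16T_{uu}T_{vv}}{\Om^4}+\Big(\frac{2m}{r^3}\Big)^2 .
\end{equation}

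We use the following extension principle.

\begin{proposition}[Dafermos--Rendall \cite{DR16}]\label{ext}
Let $R$ be a compact rectangle with future corner $P$, and suppose $R\setminus\{P\}\subset\Q$. If $r$ and $1/r$ are bounded on $R\setminus\{P\}$ and $\iint_R\Om^2<\infty$, then $P\in\Q$.
\end{proposition}

If $\pu r<0$ on the past outgoing side of $R$, then \eqref{ray} gives $\Om^2\ls-\pu r$ in $R$. In that case only the bound for $1/r$ has to be checked.

\subsection{The particle flux}
Let $\alpha=r^2\int f|p_u|\,d\mu$ and $\beta=r^2\int f|p_v|\,d\mu$. Conservation of the particle current says that
\[
d\Phi=\beta\,dv-\alpha\,du
\]
for a smooth function $\Phi$ on $\Q$. It is non-increasing in $u$, non-decreasing in $v$, and monotone along every achronal set. The \emph{flux} through an achronal curve is the increment of $\Phi$ along it. Let $\nu(E)$ denote the oscillation of $\Phi$ on a set $E$. The oscillation on the domain of dependence of an achronal curve equals that on the curve. In cases (A1) and (A2), $\Phi$ is bounded. In case (C),
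\begin{equation}\label{per}
\Phi(u-1,v+1)=\Phi(u,v)+\N,\qquad\text{with }\N>0\text{ if }f\not\equiv0 .
\end{equation}

For a compact rectangle $R\subset\Q$, let $\V(R)=\iint_R\Om^2$, and let $\tau(R)$ be the supremum of the lengths $\int\Om\sqrt{\dot u\dot v}$ of causal curves in $R$. If $|R|$ is the coordinate area, then $\tau(R)\leq|R|^{1/2}\sup_R\Om$.

\begin{lemma}\label{flux}
We have
\begin{gather}
r^2T_{uv}\leq\tfrac12\Om\sqrt{1+L_0^2/r^2}\,\sqrt{\alpha\beta},\label{f1}\\
\alpha^2\ls r^2T_{uu},\qquad\beta^2\ls r^2T_{vv},\label{f2}
\end{gather}
where the constants depend only on $L_0$ and $\sup f$. If $r\geq c>0$ on a compact rectangle $R\subset\Q$, then
\begin{equation}\label{f3}
\iint_RT_{uv}\leq C(c,L_0)\,\nu(R)\,\tau(R).
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{shell} and Cauchy--Schwarz. With $q=|p_v|$, \eqref{shell} gives
\[
\beta=\pi\int f\,dq\,d(L^2),\qquad r^2T_{vv}=\pi\int fq\,dq\,d(L^2).
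\]
Splitting at $q=k$ gives $\beta\leq\pi kL_0^2\sup f+r^2T_{vv}/k$, and we optimise in $k$. The bound for $\alpha$ is the same.

The functions $\alpha$ and $\beta$ vanish simultaneously. So a regular level set of $\Phi$ in $R$ consists of timelike arcs tangent to $\beta\pu+\alpha\pv$. No two of its points are spacelike separated, since otherwise $\Phi$ would be constant on a null segment through one of them. Its total length is thus at most $\tau(R)$. By Sard's theorem and the coarea formula,
\[
\iint_R\Om\sqrt{\alpha\beta}=\int\mathrm{length}\,(R\cap\{\Phi=y\})\,dy\leq\nu(R)\,\tau(R).
\]
Together with \eqref{f1} this proves \eqref{f3}.
\end{proof}

\subsection{Bounds for $r$}
Here the data are of type (C) or (A2), so that $r_{\min}=\min_\Sigma r>0$.

\begin{lemma}\label{low}
If $r(q)<r_{\min}$, then $q$ is trapped, $\K(q)\geq4r(q)^{-4}$, and $r\leq r(q)$ in the future of $q$.
\end{lemma}

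\begin{proof}
The radius decreases somewhere on each of the two null segments from $\Sigma$ to $q$. By concavity $q$ is trapped. So $2m>r$, and \eqref{K} bounds $\K$ from below. Since the whole set $\{r<r_{\min}\}$ is trapped, $r$ decreases along future causal curves starting in it.
\end{proof}

\begin{lemma}\label{up}
Let $R=[u_0,u_1]\times[v_0,v_\infty)\subset\Q$, with $v_\infty<\infty$ in case (A2). If $r$ and $1/r$ are bounded on the side $u=u_1$, then they are bounded on $R$.
\end{lemma}

\begin{proof}
The lower bound for $r$ follows from Lemma \ref{low}.

Suppose $\Lambda>0$ and $r(u,v)^2\geq3/\Lambda$. Let $\xi\in[0,1]$ be an affine parameter on the segment from $(u,v)$ to $(u_1,v)$. By concavity $r\geq(1-\xi)\,r(u,v)$, and so $\int_0^1(\Lambda r^2-1)\,d\xi\geq0$. Now \eqref{eqr} gives $\pv(r^2)(u,v)\leq\pv(r^2)(u_1,v)$. Therefore
\[
r^2(u,v)\leq\max\{3/\Lambda,\,r^2(u,v_0)\}+\int_{v_0}^{v_\infty}|\pv(r^2)(u_1,v')|\,dv' .
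\]
The integral is finite, because $r$ is bounded and concave on $u=u_1$.

Suppose $\Lambda=0$. We follow \cite{Bu}. Given $q\in R$ and $\epsilon>0$, maximise $r-\epsilon(u+v)$ over the compact past triangle of $q$. If the maximum is attained off $\Sigma$, then $\pu r,\pv r\geq\epsilon$ there, so $r<2m$ and $Z$ is future timelike. Follow $-Z$ from that point. By \eqref{Z}, $m$ does not decrease and $r$ decreases. Hence $\pu r\,\pv r$ stays bounded below, and the curve reaches $\Sigma$. Letting $\epsilon\to0$, we find that $r(q)$ is at most the maximum of $r$ and $2m$ on the base of the triangle. This is bounded independently of $q$, by compactness or by periodicity.
\end{proof}

\section{Bounds for $\Omega^2$}
We first treat strips around rays of finite affine length.

\begin{proposition}\label{local}
Let $I$ be a compact interval, and suppose that $I\times[v_0,v_\infty)\subset\Q$ and that $\Phi$ is bounded there. Suppose that the ray $u=\bar u\in I$ has finite affine length and $\inf r>0$. Then for some $\delta>0$, on the part $|u-\bar u|\leq\delta$ of this strip, $r$ is bounded and $\iint(\Om^2+T_{uv})<\infty$.
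\end{proposition}

\begin{proof}
Reparametrise $v$ so that $\Om=1$ on the ray. Then $v$ ranges over a finite interval. By concavity $r$ is bounded on the ray, and hence so is $Y$. Let $\eta=\frac12\min\{1,\inf r^2(\bar u,\cdot)\}$, and make the bootstrap assumption $|Y(u,v)-Y(\bar u,v)|\leq\eta$. Then $r$, $1/r$ and $\Om$ are bounded independently of $\delta\leq1$, and \eqref{f3} gives $\iint(\Om^2+T_{uv})\ls\delta^{1/2}$. Integrating \eqref{eqr} and \eqref{eqW}, we get
\[
|Y(u,v)-Y(\bar u,v)|\leq|Y(u,v_0)-Y(\bar u,v_0)|+C\delta^{1/2}.
\]
For small $\delta$ this is at most $\eta/2$, which closes the bootstrap.
\end{proof}

Every compact rectangle $R\subset\Q$ has null coordinates in which $\Om=1$ on both past sides and the past corner is the origin. We call them \emph{normalised}, and write $\Pi(R)$ for the area of $R$ in them. If $R=[u_0,u_1]\times[v_0,v_1]$ in arbitrary null coordinates, then
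\[
\Pi(R)=\Om^{-2}(u_0,v_0)\int_{u_0}^{u_1}\Om^2(u,v_0)\,du\int_{v_0}^{v_1}\Om^2(u_0,v)\,dv .
\]
The next proposition is the main estimate of the paper.

\begin{proposition}\label{key}
Given $0<r_1<r_2$, there are $\nu_0>0$ and $\Pi_0<\infty$, depending only on $r_1,r_2,L_0,\Lambda$, with the following property. If $R\subset\Q$ is a compact rectangle on which $r_1\leq r\leq r_2$ and $\nu(R)\leq\nu_0$, then $\Pi(R)\leq\Pi_0$.
\end{proposition}

\begin{proof}
All constants depend only on $r_1,r_2,L_0,\Lambda$, and we take $\nu_0\leq1$. In the normalised coordinates of any subrectangle of $R$,
\begin{equation}\label{logO}
\log\Om^2(u,v)=\int_0^u\!\!\int_0^v\pu\pv W+O(1).
\end{equation}

\emph{Step 1. If $R'\subset R$ and $1\leq\tau(R')\leq2$, then $\V(R')\geq c_1>0$.} We may assume $\V(R')\leq1$. By \eqref{eqW} and \eqref{f3}, $\iint_{R'}|\pu\pv W|\ls1$. So $\Om\approx1$ in the normalised coordinates of $R'$, by \eqref{logO}. Hence $1\leq\tau(R')^2\ls\Pi(R')\ls\V(R')$.

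\emph{Step 2. Every $R'\subset R$ satisfies $\tau(R')\leq2+\V(R')/c_1$.} Take a causal curve in $R'$ of length greater than $\tau(R')-1$. Cut from it more than $\tau(R')-2$ consecutive pieces of length $1$. The endpoints of these pieces span rectangles with disjoint interiors. Each has $1\leq\tau\leq2$, since otherwise we could lengthen the curve by more than $1$. Now apply Step 1 and sum.

\emph{Step 3.} Use the normalised coordinates of $R$, and put $\V(u,v)=\int_0^u\int_0^v\Om^2$. By \eqref{eqW}, \eqref{logO}, \eqref{f3} and Step 2,
\[
\log\Om^2\geq\frac{\V}{4r_2^2}-C\nu_0\Big(2+\frac{\V}{c_1}\Big)-C .
\]
For small $\nu_0$ we conclude that $\Om^2\geq c_2e^{c_3\V}$ with $c_2,c_3>0$. Thus
\[
\V(u,v)\geq\int_0^u\!\!\int_0^vc_2e^{c_3\V}.
\]
Let $k=c_2c_3/2$. The function $-\frac2{c_3}\log(1-kuv)$ solves the corresponding equation on $\{kuv<1\}$. It is the increasing limit of the Picard iterates starting from $0$, and by induction each iterate is at most $\V$. Since $\V$ is bounded on $R$, we must have $k\,\Pi(R)<1$.
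\end{proof}

\begin{corollary}\label{cor}
Suppose that $r$, $1/r$ and $\Phi$ are bounded on $[u_0,u_1]\times[v_0,v_\infty)\subset\Q$. Then every outgoing ray in this strip with $u<u_1$ has finite affine length.
\end{corollary}

\begin{proof}
Fix $u<u_1$. Choose $V<v_\infty$ so that the flux through $\{u\}\times[V,v_\infty)$ is at most $\nu_0/2$. Then choose $\delta>0$ so that the flux through $[u,u+\delta]\times\{V\}$ is at most $\nu_0/2$. By Proposition \ref{key}, $\Pi([u,u+\delta]\times[V,v])\leq\Pi_0$ for all $v<v_\infty$. This bounds $\int_V^{v_\infty}\Om^2(u,v)\,dv$.
\end{proof}

\section{Inextendibility}
\subsection{The event horizon}
The bound for $r$ in the next lemma goes back to \cite{Da}. We include its proof because we allow anti-trapped spheres.

\begin{lemma}\label{hor}
Suppose that an end of mass $M$ has an event horizon. Then for large $v$ we have $\pu r<0$ in $\Q$, and $\pv r\geq0$ and $r\leq2M$ on the horizon. The horizon has infinite affine length.
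\end{lemma}

\begin{proof}
Choose $v_0$ so that $\pu r<0<\pv r$, $m=M$ and $r>2M$ on $\Sigma\cap\{v\geq v_0\}$. By \eqref{ray}, $\pu r<0$ for $v\geq v_0$. So all rays with $u<u_H$ escape. They have $\pv r>0$ by concavity, and hence $\pv r\geq0$ on the horizon.

We claim that if $v_1\geq v_0$ and $r_1=r(u_1,v_1)>2M$, then the ray $u=u_1$ escapes. Follow an incoming ray from $\Sigma\cap\{v\geq v_0\}$. By \eqref{eqm}, $m\leq M$ as long as $\pv r\geq0$. This keeps $\pv r$ from vanishing while $r>2M$. Consequently $\pv r>0$, $m\leq M$ and $r\geq r_1$ in $\Q\cap\{u\leq u_1,\,v\geq v_1\}$. By Proposition \ref{ext}, the ray $u=u_1$ continues for all $v$, and $m\geq m(u_1,v_1)$ on it. Let
\[
\kappa=\frac{\Om^2}{-4\pu r}=\frac{\pv r}{1-2m/r}.
\]
From \eqref{ray} and \eqref{eqm},
\[
-\pu\log\kappa=\frac{rT_{uu}}{-\pu r}\leq\frac{-2\pu m}{r_1-2M}.
\]
Integrating from an escaping ray $u=u'$ in the Schwarzschild region gives $\pv r(u_1,v)\gtrsim\pv r(u',v)$. The claim follows.

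The condition $r>2M$ is open, so the definition of $u_H$ forces $r\leq2M$ on the horizon. If the horizon had finite affine length, Proposition \ref{local} would bound $r$ on a nearby escaping ray.
\end{proof}

\subsection{Absence of regular Cauchy horizons}
Call a radial null ray \emph{regular} if it has finite affine length, finite flux, and $\inf r>0$. By concavity, $r$ is bounded on a regular ray.

\begin{proposition}\label{noCH}
Let the data be as in Theorem \ref{thm1}. If $\{u_1\}\times[v_0,v_\infty)\subset\Q$ is regular, then $v_\infty<\infty$ and $(u_1,v_\infty)\in\Q$. The same holds with $u$ and $v$ exchanged.
\end{proposition}

\begin{proof}
\emph{Case 1: $v_\infty<\infty$.} Since $(-v_\infty,v_\infty)\in\Sigma$, we can choose $u_0\in(-v_\infty,u_1)$ with $(u_0,v_\infty)\in\Q$. After increasing $v_0$, we have $R=[u_0,u_1]\times[v_0,v_\infty)\subset\Q$. The past of $R$ meets $\Sigma$ in a bounded set, so $\Phi$ is bounded on $R$. By Lemma \ref{up}, so are $r$ and $1/r$. By Corollary \ref{cor}, all outgoing rays in $R$ have finite affine length. Proposition \ref{local} and the compactness of $[u_0,u_1]$ give
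\begin{equation}\label{L1}
\iint_R(\Om^2+T_{uv})<\infty .
\end{equation}
If $(u_1,v_\infty)\notin\Q$, the first point of $[u_0,u_1]\times\{v_\infty\}$ outside $\Q$ would contradict Proposition \ref{ext}.

\emph{Case 2: $v_\infty=\infty$, type (A2).} The ray $u=u_1$ does not escape, so $u_H\leq u_1$ and there is an event horizon. It has infinite affine length by Lemma \ref{hor}, so $u_H<u_1$. For large $v_0$, on $[u_H,u_1]\times[v_0,\infty)$, we have $r\leq2M$ by Lemma \ref{hor} and $\inf r>0$ by Lemma \ref{low}. This contradicts Corollary \ref{cor}.

\emph{Case 3: $v_\infty=\infty$, type (C).} Let $R=[u_1-3,u_1]\times[v_0,\infty)$ with $v_0$ large. The ray $u=u_1$ has finite flux, so $\Phi$ is bounded on $R$ by \eqref{per} and monotonicity. As in Case 1, $r$ and $1/r$ are bounded and \eqref{L1} holds. Thus $\pu\pv Y\in L^1(R)$.

Normalise $\Om=1$ on $u=u_1$ by reparametrising $v$. Then $Y$ has a limit along this ray. Hence $r$ and $\Om$ converge, uniformly in $u$, to positive continuous functions $r_\infty(u)$ and $\Om_\infty(u)$. The function $r_\infty$ has period $1$ and is concave in the parameter $\int\Om_\infty^2du$. So it is constant. By concavity, $\Om^{-2}\pu r$ lies between the forward and backward difference quotients of $r$. It therefore tends to $0$ at $u=u_1-2$ and at $u=u_1-1$. Now \eqref{ray} and \eqref{f2} give
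\[
\Big(\int_{u_1-2}^{u_1-1}\alpha\,du\Big)^2\ls\int_{u_1-2}^{u_1-1}T_{uu}\,du\to0 .
\]
But in the original coordinates, \eqref{per} shows that
\[
\int_{u_1-2}^{u_1-1}\alpha(u,v)\,du=\N+\Phi(u_1-1,v-1)-\Phi(u_1-1,v)\to\N>0 .
\]
This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
It remains to show that an extension produces regular rays. We use the rotation fields as in \cite{DR05b}, and a continuity argument of the kind introduced in \cite{Sb}.

Suppose that the development $\M$ has a $C^2$ extension $\widetilde\M$. By \cite[Lemma 2.17]{Sb} there is a timelike curve $\gamma:[0,1]\to\widetilde\M$ with $\gamma([0,1))\subset\M$ and $\gamma(1)\notin\M$. Our hypotheses are invariant under time reversal, so we may assume that $\gamma$ is future directed and lies to the future of $\Sigma$. Write $\gamma(s)=(u(s),v(s),\omega(s))$ with $\omega(s)\in S^2$. Let $(u_\infty,v_\infty)$ be the limit of $(u(s),v(s))$, with infinite values allowed. It is not a point of $\Q$.

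Take a coordinate ball $B$ centred at $\gamma(1)$ on which the Christoffel symbols and the curvature are bounded. Take it so small that the Euclidean length of a causal curve in $B$ is at most a fixed multiple of the distance between its endpoints. By Lemma \ref{low}, $\inf r>0$ on the part of $\M\cap B$ to the future of $\Sigma$.

For a Killing field $X$ of $\M$, the tensor $\nabla\nabla X$ is a contraction of $X$ with the curvature. So along a curve in $\M\cap B$ of Euclidean length $\ell$, the quantity $|X|+|\nabla X|$ grows by at most a factor $e^{C\ell}$. In particular the rotation fields $X_1,X_2,X_3$ and their derivatives are bounded along $\gamma$. Since $r^4|\dot\omega|^2=\sum_ig(X_i,\dot\gamma)^2$, the function $\omega$ is Lipschitz.

Fix $s_0$ close to $1$, and write $\gamma(s_0)=(u_0,v_0,\omega_0)$. For $s\in[s_0,1)$ let $\hat\gamma(s)=(u(s),v(s),\omega_0)$. This point is obtained from $\gamma(s)$ by a rotation through an angle $O(1-s_0)$. By the growth bound, the orbit of this rotation stays in $B$ and has length $O(1-s_0)$. So $\hat\gamma(s)$ is within $O(1-s_0)$ of $\gamma(1)$.

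Let $R_s=[u_0,u(s)]\times[v_0,v(s)]\times\{\omega_0\}$, regarded as a subset of $\M$. Each of its points lies on a causal curve in $R_s$ from $\gamma(s_0)$ to $\hat\gamma(s)$. Hence if $R_s\subset B$, then $R_s$ lies in the closed ball $B'$ of half the radius. By continuity in $s$, $R_s\subset B'$ for all $s<1$.

Every radial null ray contained in $B'$ is regular. Indeed, it has finite Euclidean length, so its affine tangent is bounded above and below, and its affine length is finite. Moreover $r$ is bounded on it by concavity, and the Ricci curvature along the tangent is bounded. By \eqref{f2} the flux is finite.

Apply Proposition \ref{noCH} to the incoming rays $[u_0,u_\infty)\times\{v\}$ for $v_0\leq v<v_\infty$. We find that $u_\infty<\infty$ and $\{u_\infty\}\times[v_0,v_\infty)\subset\Q$. At the angle $\omega_0$ this outgoing ray lies in $B'$, by continuity, so it is regular too. Proposition \ref{noCH} now gives $(u_\infty,v_\infty)\in\Q$, a contradiction. \qed

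\section{Refined Estimates at $r=0$}
From now on we write $a=-r\pu r$ and $b=-r\pv r$. We begin with an estimate along the level sets of $r$.

\begin{proposition}\label{level}
Let $\mathcal C\subset\Q$ be an achronal curve of trapped spheres on which $r\leq r_0$ and $2m-r\geq c_0>0$, where $\Lambda r_0^2\leq1$. Let $\D\subset\Q$ be its future domain of dependence. Then $\D$ is trapped, and
\[
\iint_\D r^2T_{uv}\leq C(L_0,r_0,c_0)\,\nu(\mathcal C).
\]
\end{proposition}

\begin{proof}
The region $\D$ is trapped by \eqref{ray}. So $r\leq r_0$ there and $Z$ is past timelike. By \eqref{Z}, $Z(2m-r)\leq0$. Following $Z$ back to $\mathcal C$, we get $2m-r\geq c_0$ in $\D$. Since $\Om^2=4r\,\pu r\,\pv r/(2m-r)$, \eqref{f1} gives
\[
r^2T_{uv}\ls r^{-1/2}\big(\beta|\pu r|+\alpha|\pv r|\big).
\]
Use $r$ in place of $u$ as a variable of integration in the first term, and in place of $v$ in the second. The integral of the right side becomes
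\[
\int_0^{r_0}\varrho^{-1/2}\Big(\int_{\D\cap\{r=\varrho\}}\beta|dv|+\alpha|du|\Big)\,d\varrho .
\]
The inner integral is the flux through an achronal subset of $\D$, so it is at most $\nu(\mathcal C)$.
\end{proof}

Fix a trapped rectangle $R=[u_1,u_2]\times[v_1,v_2]$, and let $\D=R\cap\Q$. Constants may depend on the solution on the past sides. By \eqref{ray},
\begin{equation}\label{Oup}
\Om^2\ls\min\{|\pu r|,|\pv r|\},\qquad\text{that is,}\qquad e^W\ls\min\{a,b\}.
\end{equation}
Equation \eqref{eqr} reads
\begin{equation}\label{ab}
\pv a=\pu b=\tfrac14\Om^2(1-\Lambda r^2)-r^2T_{uv}.
\end{equation}
With \eqref{Oup}, it gives $a,b\ls1$. With Proposition \ref{level}, it gives $\pu b\in L^1(\D)$. So for almost every $v$, the function $b$ has a limit $b_*(v)\geq0$ at the end of the incoming segment in $\D$. Let $J$ be the set of $v$ for which this segment ends at a point outside $\Q$.

\begin{lemma}\label{zero}
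If $P\in R\setminus\Q$, then $r(q)\to0$ as $q\in\D$ tends to $P$.
\end{lemma}

\begin{proof}
Among the points of $R\setminus\Q$ in the causal past of $P$, let $P'$ minimise $u+v$. By Proposition \ref{ext}, there are points $q'\in\D$ in the chronological past of $P'$ with $r(q')$ arbitrarily small. Every $q$ near $P$ lies in the future of $q'$, so $r(q)\leq r(q')$.
\end{proof}

For $v_0\in J$, let $P=(u_0,v_0)$ be the endpoint and $D_0=D_0(v_0)=[u_1,u_0)\times[v_1,v_0]$.

\begin{proposition}\label{good}
For almost every $v_0\in J$ with $b_*(v_0)>0$, the following hold:
\begin{gather}
\frac1{v_0-v}\int_v^{v_0}b(u,v')\,dv'\to b_*(v_0)\quad\text{as }(u,v)\to P\text{ in }D_0,\ v<v_0,\label{avg}\\
v_0-v\leq j\,r^2(u,v)\quad\text{in }D_0,\text{ for some integer }j,\label{cone}\\
\iint_{D_0}T_{uv}<\infty .\label{Tint}
\end{gather}
\end{proposition}

\begin{proof}
Let $h_k(v)$ be the integral of $|\pu b|$ over the part of the incoming segment where $r\leq1/k$. Then $h_k\in L^1$ and $h_k\to0$ almost everywhere. Let $v_0$ be a Lebesgue point of $b_*$ and of every $h_k$, with $h_k(v_0)\to0$. If $(u,v)\in D_0$ and $r(u,v)\leq1/k$, then
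\[
|b(u,v')-b_*(v')|\leq h_k(v')\quad\text{for almost every }v'\in[v,v_0].
\]
By Lemma \ref{zero}, the upper limit of the error in \eqref{avg} is at most $h_k(v_0)$, for every $k$. This proves \eqref{avg}.

Since $r^2(u,v)\geq2\int_v^{v_0}b\,dv'$, the bound \eqref{cone} holds near $P$. It holds in the rest of $D_0$ because $r$ is decreasing in $u$ and $v$.

Let $G_j$ be the set of $v_0\in J$ satisfying \eqref{cone} with a given $j$. It is measurable, because \eqref{cone} can be tested at rational points and $u_0$ is monotone in $v_0$. A point $(u,v)$ belongs to $D_0(v_0)$ with $v_0\in G_j$ only if $v\leq v_0\leq v+j\,r^2(u,v)$. By Fubini's theorem and Proposition \ref{level},
\[
\int_{G_j}\Big(\iint_{D_0(v_0)}T_{uv}\Big)\,dv_0\leq j\iint_\D r^2T_{uv}<\infty .
\]
So \eqref{Tint} holds almost everywhere on each $G_j$.
\end{proof}

Fix such a $v_0$. Constants may now depend on it.

\begin{proposition}\label{logs}
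We have $\pu\pv W\in L^1(D_0)$, and $W$ has a finite limit at $P$. In $D_0$, the quantities $a$, $b$, $r\Om^2$ and $m$ are bounded above and below by positive constants.
\end{proposition}

\begin{proof}
By \eqref{Oup} and \eqref{cone},
\[
\int_{u_1}^{u_0}\frac{\Om^2}{r^2}\,du\ls\int_{u_1}^{u_0}\frac{|\pu r|}{r^2}\,du\ls(v_0-v)^{-1/2},
\]
which is integrable in $v$. With \eqref{Tint} and \eqref{eqW}, this gives $\pu\pv W\in L^1(D_0)$. Integrating from the past sides, we see that $W$ is bounded and has a limit at $P$. Now \eqref{Oup} bounds $a$ and $b$ from below. Finally $m=\frac r2+2ab\,e^{-W}$.
\end{proof}

\section{Bounds for the Kretschmann Scalar}
We first control the momenta.

\begin{proposition}\label{mom}
On the support of $f$ over $D_0$ we have $|\chi|\ls1$. Consequently
\[
T_{uu}\approx T_{uv}\approx T_{vv}\ls\Om^2r^{-4}\quad\text{in }D_0 .
\]
\end{proposition}

\begin{proof}
The geodesic equation for $u$ is
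\[
\ddot u=-2\,\pu\log\Om\;\dot u^2-\frac{2L^2\pv r}{\Om^2r^3},
\]
and similarly for $v$. Use $\Om^2\dot u\dot v=1+L^2/r^2$ and $2\pu\log\Om=\pu W+a/r^2$. With $\vartheta=L^2/(r^2+L^2)$ we obtain
\begin{equation}\label{chi}
2\dot\chi=-\pu W\,\dot u+\pv W\,\dot v-\frac{1+2\vartheta}{r^2}\,(a\dot u-b\dot v).
\end{equation}
Traced backwards, a trajectory stays in $D_0$ until it meets the past sides. There $\chi$ is bounded, because the support of $f$ over a compact subset of $\Q$ is compact. Along the trajectory,
\[
\int|\pu W|\,du\leq\int_{u_1}^{u_0}|\pu W(u,v_1)|\,du+\iint_{D_0}|\pu\pv W|\ls1,
\]
and likewise $\int|\pv W|\,dv\ls1$. Since $a\approx b$, the last term of \eqref{chi} has the sign of $-\chi$ whenever $|\chi|$ exceeds a fixed constant. Thus $|\chi|\ls1$. The bounds for $T$ follow from \eqref{shell} and the bounds on $f$ and $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
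By \eqref{K} and the triangle inequality in $\mathbb R^4$,
\begin{equation}\label{Kerr}
\K\geq\frac{16m^2}{r^6},\qquad\Big|\sqrt\K-\frac{\sqrt{48}\,m}{r^3}\Big|\ls1+\Om^{-2}\sqrt{T_{uu}T_{vv}} .
\end{equation}
Propositions \ref{logs} and \ref{mom} now give (2).

Equations \eqref{ray} can be written as
\begin{equation}\label{ray2}
\pu\log(ae^{-W})=\frac{r^2T_{uu}}a,\qquad\pv\log(be^{-W})=\frac{r^2T_{vv}}b .
\end{equation}
So $\int r^2T_{uu}\,du\ls1$ along incoming segments in $D_0$. On such a segment $|dr|\approx du/r$, and $\Om^{-2}\approx r$. Hence (3) follows from \eqref{Kerr} and Proposition \ref{mom}. Outgoing segments are treated in the same way.

For (1), it remains to show that $a$ and $b$ converge at $P$. By \eqref{ray2}, $be^{-W}$ is non-decreasing in $v$, and we know that $W$ converges. So as $(u,v)\to P$ with $d=v_0-v>0$,
\[
(1-o(1))\,\frac1d\int_{v-d}^vb(u,v')\,dv'\leq b(u,v)\leq(1+o(1))\,b(u,v_0).
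\]
The right side tends to $b_*(v_0)$. So does the left side, by \eqref{avg} applied at $v$ and at $v-d$. Thus $b\to b_*(v_0)$.

It follows from \eqref{ray2} that $\int_v^{v_0}r^2T_{vv}\,dv'\to0$. By \eqref{ab}, \eqref{Oup} and Proposition \ref{mom}, $a(u,v)-a(u,v_0)\to0$. Finally $ae^{-W}$ is monotone and bounded along $v=v_0$. So $a$ converges, and therefore so does $m$.
\end{proof}

\section{A Case Study: the Interior Near Timelike Infinity}
\subsection{Coordinates}
Let the data be as in Theorem \ref{thm3}. By Lemma \ref{hor}, we may assume that the horizon contains $\{0\}\times[1,\infty)$, with $\Om=1$ on it, and that $r$ tends to some $r_+\in(0,2M]$ along it. In the same gauge, the Schwarzschild solution of mass $r_+/2$ depends only on $x=uv$:
\[
x=4r_+(r_+-r)\,e^{r/r_+-1},\qquad\Om^2=\frac{r_+}{r}\,e^{1-r/r_+},\qquad ua=vb=r_+(r_+-r).
\]
Its singularity is at $x_s=4r_+^2/e$. We write $Y_S(x)$ for the corresponding value of $Y$.

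\subsection{Convergence away from the singularity}
\begin{proposition}\label{conv}
Let $0<x_0<x_1<x_s$. For large $v$, the segment $\{0\leq uv\leq x_1\}$ of the incoming ray lies in $\Q$, and $Y-Y_S(uv)\to0$ uniformly on it as $v\to\infty$. On $\{x_0\leq uv\leq x_1\}$, the quantities $ua$, $vb$ and $m$ also converge uniformly to their Schwarzschild values.
\end{proposition}

\begin{proof}
Given $\epsilon>0$, choose $V$ so that $|Y(0,v)-Y_S(0)|\leq\epsilon$ for $v\geq V$, and so that the flux through $\{0\}\times[V,\infty)$ is at most $\epsilon$. Let $R=[0,x_1/\lambda]\times[V,\lambda]$. For large $\lambda$, the side $v=V$ lies in $\Q$, and $Y$ and $\Phi$ oscillate by at most $\epsilon$ on it. Hence $\nu(R\cap\Q)\leq2\epsilon$.

Let $z(v)=\sup_{0\leq u\leq x_1/\lambda}|Y(u,v)-Y_S(uv)|$. Make the bootstrap assumption that $R$ lies in $\Q$ up to $v$, and that $z\leq\eta=\frac12\min\{1,r_S^2(x_1)\}$ up to $v$. Then $r$, $1/r$ and $\Om$ are bounded in terms of $x_1$ and $r_+$. Since $|R|\leq x_1$, \eqref{f3} gives $\iint T_{uv}\ls\epsilon$. Integrate \eqref{eqr} and \eqref{eqW} for both solutions and subtract. This yields
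\[
z(v)\ls\epsilon+\frac V\lambda+\frac1\lambda\int_V^vz(v')\,dv' .
\]
By Gr\"onwall's inequality, $z\ls\epsilon+V/\lambda$. For small $\epsilon$ and large $\lambda$ this improves the bootstrap assumption, and Proposition \ref{ext} gives $R\subset\Q$. Taking $v=\lambda$ proves the first statement.

The rescaled functions $Y(u/\lambda,\lambda v)$ therefore converge to $Y_S(uv)$, locally uniformly on $\{u,v>0,\ uv<x_s\}$. The radius is concave in the affine parameters, so its first derivatives lie between difference quotients. Hence they converge locally uniformly as well, which proves the second statement.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
Fix $r_1\in(0,r_+/2]$, and let $x_1$ be the value of $x$ at which the Schwarzschild radius is $r_1$. Let $\mathcal C=\{uv=x_1,\ 0<u\leq u_1\}$. Below, $o(1)$ refers to the limit $u_1\to0$. By Proposition \ref{conv}, $\mathcal C$ is trapped, and on it
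\[
r=r_1+o(1),\qquad2m=r_++o(1),\qquad vb=r_+(r_+-r_1)+o(1).
\]
The function $\Phi$ is bounded and monotone along $\mathcal C$, so $\nu(\mathcal C)=o(1)$. Proposition \ref{level} applies to $\D=\Q\cap\{uv\geq x_1,\ 0<u\leq u_1\}$, and gives
\begin{equation}\label{small}
\iint_\D r^2T_{uv}=o(1).
\end{equation}

For $(u,v)\in\D$, integrate \eqref{eqr} over the triangle between this point and $\mathcal C$. Dropping the negative term, we get
\[
0<r^2(u,v)\leq r_1^2+o(1)-\big(2r_+(r_+-r_1)-o(1)\big)\log\frac{uv}{x_1}.
\]
So $uv$ is bounded in $\D$, and for large $v$ the incoming ray ends at some $u_*(v)\leq u_1$. Together with Proposition \ref{conv}, we obtain
\[
x_s\leq\liminf_{v\to\infty}v\,u_*(v)\leq\limsup_{v\to\infty}v\,u_*(v)\leq x_1e^{r_1^2/r_+^2}.
\]
Letting $r_1\to0$ shows that $v\,u_*(v)\to x_s$.

For large $\lambda$, the rectangle
\[
\Big[\frac{x_s}{2\lambda},\frac{6x_s}{5\lambda}\Big]\times\Big[\frac\lambda2,\frac{6\lambda}5\Big]
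\]
is trapped, because $uv/x_s\in[\frac14,\frac35]$ on its past sides. It contains the endpoints $(u_*(v),v)$ with $|v/\lambda-1|\leq\frac1{10}$. Lemma \ref{zero} shows that $r\to0$ at these points, which proves (1).

Countably many of these rectangles cover all endpoints with $v$ large. By Theorem \ref{thm2}, almost every such endpoint is Schwarzschild-like unless $b_*(v)=0$. Take $r_1=r_+/2$ and $u_1$ small. If $v$ is large and $b_*(v)=0$, then \eqref{ab} gives
\[
\int_{x_1/v}^{u_*(v)}r^2T_{uv}\,du\geq b(x_1/v,v)\geq\frac{r_+^2}{4v}.
\]
By \eqref{small}, the set of these $v$ has finite measure with respect to $dv/v$. This proves (2). \qed

\begin{thebibliography}{99}
\bibitem{AG} X. An and D. Gajic, \emph{Curvature blow-up rates in spherically symmetric gravitational collapse to a Schwarzschild black hole}, arXiv:2004.11831.
\bibitem{AZ} X. An and R. Zhang, \emph{Polynomial blow-up upper bounds for the Einstein-scalar field system under spherical symmetry}, Comm. Math. Phys. 376 (2020).
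\bibitem{AKR} H. Andr\'easson, M. Kunze and G. Rein, \emph{The formation of black holes in spherically symmetric gravitational collapse}, Math. Ann. 350 (2011).
\bibitem{Bu} G. Burnett, \emph{Incompleteness theorems for the spherically symmetric spacetimes}, Phys. Rev. D 43 (1991).
\bibitem{Chr} D. Christodoulou, \emph{The formation of black holes and singularities in spherically symmetric gravitational collapse}, Comm. Pure Appl. Math. 44 (1991).
\bibitem{Da} M. Dafermos, \emph{Spherically symmetric spacetimes with a trapped surface}, Class. Quantum Grav. 22 (2005).
\bibitem{DR05} M. Dafermos and A. Rendall, \emph{An extension principle for the Einstein--Vlasov system in spherical symmetry}, Ann. Henri Poincar\'e 6 (2005).
\bibitem{DR05b} M. Dafermos and A. Rendall, \emph{Inextendibility of expanding cosmological models with symmetry}, Class. Quantum Grav. 22 (2005).
\bibitem{DR16} M. Dafermos and A. Rendall, \emph{Strong cosmic censorship for surface-symmetric cosmological spacetimes with collisionless matter}, Comm. Pure Appl. Math. 69 (2016).
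\bibitem{Eo} S. Eo, \emph{Nonlinear phase mixing in Einstein-Vlasov system near Schwarzschild spacetime}, arXiv:2609.13394.
\bibitem{Ko} J. Kommemi, \emph{The global structure of spherically symmetric charged scalar field spacetimes}, Comm. Math. Phys. 323 (2013).
\bibitem{Li} W. Li, \emph{Kasner-like description of spacelike singularities in spherically symmetric spacetimes with scalar matter}, Ann. PDE 11 (2025).
\bibitem{LO} J. Luk and S.-J. Oh, \emph{Strong cosmic censorship in spherical symmetry for two-ended asymptotically flat initial data I. The interior of the black hole region}, Ann. of Math. 190 (2019).
\bibitem{Re94} G. Rein, \emph{Static solutions of the spherically symmetric Vlasov--Einstein system}, Math. Proc. Cambridge Philos. Soc. 115 (1994).
\bibitem{Re96} G. Rein, \emph{Cosmological solutions of the Vlasov--Einstein system with spherical, plane, and hyperbolic symmetry}, Math. Proc. Cambridge Philos. Soc. 119 (1996).
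\bibitem{RT} A. Rendall and K. P. Tod, \emph{Dynamics of spatially homogeneous solutions of the Einstein--Vlasov equations which are locally rotationally symmetric}, Class. Quantum Grav. 16 (1999).
\bibitem{Sb} J. Sbierski, \emph{The $C^0$-inextendibility of the Schwarzschild spacetime and the spacelike diameter in Lorentzian geometry}, J. Differential Geom. 108 (2018).
\end{thebibliography}

\end{document}
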